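\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\aA}{\mathcal{A}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\uU}{\mathcal{U}}
\newcommand{\vV}{\mathcal{V}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sExt}{\mathcal{E}xt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ad}{ad}

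\begin{document}

\title{Geometric stability conditions on irregular surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that all stability conditions on an irregular smooth complex projective surface are geometric if and only if the surface contains no smooth rational curve. In this case the whole stability manifold is contractible. We also determine, on any smooth complex projective surface, the skyscraper sheaves which have a non-trivial truncation for some t-structure.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Bridgeland \cite{Bri07} attached to a smooth projective variety $X$ a complex manifold $\Stab(X)$, whose points are the stability conditions on the derived category $\dD^b(X)$. A stability condition is called \textit{geometric} if all skyscraper sheaves $\oO_x$ are stable of the same phase. On a surface, the subset $\Stab^{\mathrm{geo}}(X)$ of such stability conditions is well understood. It is non-empty \cite{Bri08,AB13}, it is described by the Le Potier function \cite{Del25}, and it is contractible \cite{Rek23}. Much less is known about its complement.

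Fu, Li and Zhao proved that the complement is empty when the Albanese morphism of $X$ is finite, and asked whether the converse holds \cite[Question 4.11]{FLZ22}. Dutta and Vilches \cite{DV26} recently showed that it does not, by treating smooth fibrations and genus one fibrations with integral fibers. This leaves the problem of finding the correct condition for $\Stab(X)=\Stab^{\mathrm{geo}}(X)$.

The purpose of this paper is to solve this problem for all irregular surfaces. We will see that the Albanese morphism may contract any configuration of curves of positive genus and singular rational curves, with any multiplicities, without producing a non-geometric stability condition. The only obstruction is a smooth rational curve.

\subsection{Result}
Let $S$ be a connected smooth projective surface over $\bbC$, and put $q(S)=\dim H^1(S,\oO_S)$. The space $\Stab(S)$ consists of the numerical stability conditions with the support property. Our main theorem is as follows.

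\begin{thm}[Theorem \ref{thm:main}]\label{thm:A}
Assume that $q(S)>0$.
\begin{enumerate}
\item The sheaf $\oO_x$ is stable for every $\sigma\in\Stab(S)$ if and only if the point $x$ lies on no smooth rational curve in $S$.
\item We have $\Stab(S)=\Stab^{\mathrm{geo}}(S)$ if and only if $S$ contains no smooth rational curve. In this case $\Stab(S)$ is connected and contractible.
\end{enumerate}
\end{thm}

The theorem concerns the whole space $\Stab(S)$, not one connected component. So we cannot start from a known stability condition and cross walls, and we study arbitrary t-structures instead. We say that a t-structure \textit{cuts} an object $E$ if both truncations $\tau^{\leq0}E$ and $\tau^{\geq1}E$ are non-zero. The t-structure need not be bounded. In this form the problem has an answer for every surface.

\begin{thm}[Theorem \ref{thm:cut}, Proposition \ref{prop:converse}]\label{thm:B}
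For a point $x\in S$, the following conditions are equivalent.
\begin{enumerate}
\item No t-structure on $\dD^b(S)$ cuts $\oO_x$.
\item We have $q(S)>0$, and $x$ lies on no smooth rational curve in $S$.
\end{enumerate}
\end{thm}

Under these conditions $\oO_x$ is stable for every locally finite stability condition, whether or not it is numerical or has the support property.

The difficult curves are the singular rational ones. If $\nu\colon\bbP^1\to C$ is the normalization of such a curve, then $\nu_*\oO_{\bbP^1}$ is fixed by all line bundles of degree zero on $C$. Hence twisting by line bundles does not distinguish $C$ from $\bbP^1$. Moreover, the truncations of $\oO_x$ may live on arbitrary thickenings of reducible curves. We deal with both points by the following structure theorem, and by its extension to a pair of sheaves which differ at one point.

\begin{thm}[Theorem \ref{thm:rigid}]\label{thm:C}
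Let $F$ be a coherent sheaf on $S$ of dimension at most one with $\Ext^1(F,F)=0$. Then for every $p\in S$ there is an isomorphism
\[
\widehat F_p\cong \widehat\oO_{S,p}/(f_1)\oplus\cdots\oplus\widehat\oO_{S,p}/(f_m),\qquad f_1\mid f_2\mid\cdots\mid f_m,
\]
and the support of $F$ is a union of smooth rational curves.
\end{thm}

\subsection{Relation to existing work}

On a smooth curve of positive genus, no t-structure cuts a skyscraper sheaf. This goes back to Gorodentsev, Kuleshov and Rudakov \cite{GKR04}, and it underlies Macr\`i's description of the stability manifold \cite{Mac07}. Theorem \ref{thm:B} is its analogue in dimension two.

The theorem of Fu, Li and Zhao \cite{FLZ22} rests on the invariance of numerical stability conditions under $\Pic^0$, following Polishchuk \cite{Pol07}. For free quotients of surfaces with finite Albanese morphism, the geometric stability conditions form a connected component \cite{Del25,DHL25}.

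The closest work is that of Dutta and Vilches \cite{DV26} on surfaces fibered over a curve of positive genus. They prove $\Stab(S)=\Stab^{\mathrm{geo}}(S)$ when all fibers are smooth of positive genus, and when all fibers are integral of arithmetic genus one. They restrict stability conditions to the objects supported on a fibre, using \cite{LMPSZ}. Then they use an argument of Kawatani \cite{Kaw26} in the first case and the Calabi--Yau property in the second. Theorem \ref{thm:A} contains both cases. It also covers singular fibers of higher genus, reducible and non-reduced fibers, and surfaces whose Albanese morphism is generically finite but not finite. Their results in higher dimension, and their contractibility theorem for $\bbP^1$-bundles, are not contained in ours.

The new part of Theorem \ref{thm:A} is the absence of non-geometric stability conditions. Their existence is due to Toda \cite{Tod13} for $(-1)$-curves, to Tramel and Xia \cite{TX22} for more negative smooth rational curves, and to Uchiba \cite{Uch21} for $\bbP^1$-bundles.

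Our proof uses three known techniques. Twisting a truncation triangle by line bundles close to $\oO_S$ is an argument of Kawatani and Okawa \cite{KO15} for semiorthogonal decompositions. The spectral sequence of Lemma \ref{lem:ss} was used on surfaces by Ishii and Uehara \cite{IU05}, and for projections of skyscraper sheaves by Pirozhkov \cite{Pir23}. The linear algebra in Proposition \ref{prop:local} concerns families of matrices whose centralizers have constant dimension, as in Wasow's theorem \cite{Was62}.

\subsection{Future directions}
We do not determine which surfaces with $q(S)=0$ carry only geometric stability conditions. The criterion of Theorem \ref{thm:A} fails for them, because every projective K3 surface has non-geometric stability conditions \cite{Bri08}. Dutta asks what happens for free quotients of products of curves of genus at least two \cite{Dut26}. Theorem \ref{thm:A} gives the answer for the irregular ones. Theorem \ref{thm:B} shows that for the regular ones it is not enough to consider arbitrary t-structures.

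It would also be interesting to know whether $\Stab(S)$ is connected for every irregular surface.

\section{Preliminaries}

Points are closed points, and $\hH^i(E)$ denotes the $i$-th cohomology sheaf of $E\in\dD^b(S)$. The dimension of a sheaf is the dimension of its support.

\subsection{Stability conditions and t-structures}

We write a t-structure as the pair $(\uU,\vV)=(\dD^{\leq0},\dD^{\geq1})$.

\begin{defi}
A t-structure on $\dD^b(S)$ is a pair $(\uU,\vV)$ of strictly full additive subcategories with the following properties.
\begin{enumerate}
\item $\uU[1]\subset\uU$, $\vV[-1]\subset\vV$ and $\Hom(\uU,\vV)=0$.
\item Every object $E$ fits into an exact triangle $A\to E\to B$ with $A\in\uU$ and $B\in\vV$.
\end{enumerate}
The triangle in (2) is called the truncation triangle of $E$. The t-structure cuts $E$ if $A\neq0$ and $B\neq0$, that is, if $E\notin\uU$ and $E\notin\vV$.
\end{defi}

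A truncation triangle satisfies
\begin{equation}\label{eq:orth}
\Hom(A,B[j])=0\qquad\text{for all }j\leq0.
\end{equation}

A stability condition $\sigma=(Z,\pP)$ consists of a central charge $Z\colon K(S)\to\bbC$ and a compatible slicing $\{\pP(\phi)\}_{\phi\in\bbR}$; see \cite{Bri07}. We always assume that it is locally finite. Then each $\pP(\phi)$ is an abelian category of finite length, and its simple objects are called stable of phase $\phi$. We have $\sigma\in\Stab(S)$ if $Z$ factors through the numerical Grothendieck group $K_{\mathrm{num}}(S)$ and the ratio $\lVert[E]\rVert/|Z(E)|$ is bounded on non-zero semistable objects. Here $\lVert-\rVert$ is any norm on $K_{\mathrm{num}}(S)\otimes\bbR$.

\begin{lem}\label{lem:stable}
If $\oO_x$ is not stable for a stability condition $\sigma=(Z,\pP)$, then some t-structure cuts $\oO_x$.
\end{lem}
\begin{proof}
If $\oO_x$ is not semistable, we take $(\pP(>\phi),\pP(\leq\phi))$, where $\phi$ is the smallest phase of a Harder--Narasimhan factor of $\oO_x$.

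Suppose that $\oO_x\in\pP(\phi)$ is not simple, and choose a simple subobject $G\subset\oO_x$. Let $\uU$ be the extension closure of $\pP(>\phi)$ and $G$. Let $\vV$ be the extension closure of $\pP(<\phi)$ and the objects $E\in\pP(\phi)$ with $\Hom(G,E)=0$. Every object of $\pP(\phi)$ has a largest subobject whose composition factors are all isomorphic to $G$, and the quotient by this subobject lies in $\vV$. Hence $(\uU,\vV)$ is a t-structure.

We have $\oO_x\notin\vV$. If $\oO_x\in\uU$, then all composition factors of $\oO_x$ are isomorphic to $G$. The composition $\oO_x\twoheadrightarrow G\hookrightarrow\oO_x$ is then neither zero nor invertible, which contradicts $\End(\oO_x)=\bbC$.
\end{proof}

We will use the following two results only in Section 5.

\begin{thm}[{\cite[Proposition 2.9]{FLZ22}, \cite{Rek23}}]\label{thm:geo}
If $\sigma\in\Stab(S)$ and all skyscraper sheaves are $\sigma$-stable, then they have the same phase. The space $\Stab^{\mathrm{geo}}(S)$ is contractible.
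\end{thm}

\begin{thm}[{\cite[Theorem 5.4]{TX22}}]\label{thm:TX}
Let $C\subset S$ be a smooth rational curve with $C^2=-n\leq-2$. Then there is $\sigma\in\Stab(S)$ such that $\oO_x$ is strictly $\sigma$-semistable for every $x\in C$.
\end{thm}

The construction in \cite{TX22} starts from a nef divisor which is zero on $C$ and positive on all other curves. Such a divisor always exists: we may take $nH+(H\cdot C)C$ with $H$ ample.

\subsection{Morphisms and cohomology sheaves}

We collect four standard facts.

\begin{lem}\label{lem:ss}
Let $A,B\in\dD^b(S)$. For all integers $i$ and $j$, the space
\[
\Ext^1(\hH^i(A),\hH^{i+j-1}(B))
\]
is a subquotient of $\Hom(A,B[j])$.
\end{lem}
\begin{proof}
Consider the spectral sequence
\[
E_2^{a,b}=\bigoplus_i\Ext^a(\hH^i(A),\hH^{i+b}(B))\ \Longrightarrow\ \Hom(A,B[a+b]).
\]
Since $S$ is a smooth surface, $E_2^{a,b}=0$ unless $0\leq a\leq2$. So all differentials into and out of the column $a=1$ vanish.
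\end{proof}

\begin{lem}\label{lem:minimal}
Let $A\in\dD^b(S)$ and $x\in\Supp A$. Let $t$ be the largest integer with $x\in\Supp\hH^t(A)$.
\begin{enumerate}
\item If $x\in\Supp\hH^i(A)$, then $\Hom(A,\oO_x[-i])\neq0$.
\item If $i>t$, then $\Hom(A,\oO_x[-i])=0$.
\item There is a morphism $w\colon A\to\oO_x[-t]$ with $\hH^t(w)\neq0$.
\end{enumerate}
\end{lem}
\begin{proof}
Represent the stalk $A_x$ by a minimal complex $P^\bullet$ of free $\oO_{S,x}$-modules. Then $\Hom(A,\oO_x[-i])$ is dual to $P^i\otimes\bbC$, where $\bbC$ is the residue field. This gives (1). By Nakayama's lemma $P^i=0$ for $i>t$, and so $P^t\otimes\bbC=\hH^t(A)_x\otimes\bbC$. This gives (2) and (3).
\end{proof}

\begin{lem}\label{lem:point}
Let $M$ be a non-zero coherent sheaf supported at $x$. Let $G$ be a coherent sheaf of dimension at most one with $x\in\Supp G$. Then $\Ext^1(M,G)\neq0$.
\end{lem}
\begin{proof}
Since $G$ has rank zero, $\chi(M,G)=0$. By Serre duality, $\Ext^2(M,G)$ is dual to $\Hom(G,M)$, which contains a non-zero map $G\twoheadrightarrow\oO_x\hookrightarrow M$.
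\end{proof}

\begin{lem}\label{lem:localglobal}
Let $F$ and $G$ be coherent sheaves of dimension at most one with $\Ext^1(F,G)=0$. Then $H^1(S,\sHom(F,G))=0$, and $\sExt^1(F,G)$ has no non-zero subsheaf of finite length.
\end{lem}
\begin{proof}
We have $H^2(S,\sHom(F,G))=0$. So the local-to-global spectral sequence gives an exact sequence
\[
0\to H^1(S,\sHom(F,G))\to\Ext^1(F,G)\to H^0(S,\sExt^1(F,G))\to0.
\]
Both outer terms vanish, and a non-zero sheaf of finite length has a non-zero section.
\end{proof}

\section{Rigid sheaves of dimension one}

\subsection{The local structure}

We project a one-dimensional module to a line, so that it becomes a matrix depending on one parameter. The hypothesis below will then say that the centralizer of this matrix does not jump.

\begin{prop}\label{prop:local}
Let $R=\bbC[[s,y]]$, and let $M$ be a finitely generated $R$-module of dimension at most one. Assume that $\Ext^1_R(M,M)$ has no non-zero submodule of finite length. Then
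\[
M\cong R/(f_1)\oplus\cdots\oplus R/(f_m)
\]
for some non-zero elements $f_i\in R$ with $f_1\mid f_2\mid\cdots\mid f_m$.
\end{prop}
\begin{proof}
The module $M$ is killed by some non-zero $h\in R$. After a linear change of coordinates, $s$ does not divide $h$. Then $M$ and $\Ext^1_R(M,M)$ are finitely generated over $\Lambda=\bbC[[s]]$. The $\Lambda$-torsion part of $\Ext^1_R(M,M)$ is an $R$-submodule of finite length, so it is zero.

Let $Y\in\End_\Lambda(M)$ be multiplication by $y$, and put $\ad Y=[Y,-]$. For $\varphi\in\End_\Lambda(M)$, let $y$ act on $M\oplus M$ by
\[
\begin{pmatrix}Y&\varphi\\0&Y\end{pmatrix}.
\]
This operator is nilpotent modulo $s$, so it defines an $R$-module, which is an extension of $M$ by $M$. The extension splits if and only if $\varphi$ lies in the image of $\ad Y$. We obtain a $\Lambda$-linear injection
\[
\Coker\bigl(\ad Y\colon\End_\Lambda(M)\to\End_\Lambda(M)\bigr)\hookrightarrow\Ext^1_R(M,M).
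\]
Therefore $\Coker(\ad Y)$ is a free $\Lambda$-module.

First, we show that $M$ is free over $\Lambda$. Let $T\subset M$ be the $\Lambda$-torsion submodule. It is preserved by every $\varphi\in\End_\Lambda(M)$, and we write $\tau(\varphi)$ for the trace of $\varphi$ on $T/sT$. The function $\tau$ vanishes on commutators, hence on the image of $\ad Y$. If $T\neq0$, then $M$ has a direct summand $\Lambda/(s^a)$ with $a>0$. The projection $e$ onto this summand satisfies $s^ae=0$ and $\tau(e)=1$. So $e$ gives a non-zero torsion element of $\Coker(\ad Y)$, a contradiction.

Thus $M\cong\Lambda^n$ and $Y$ is an $n\times n$ matrix over $\Lambda$. As an $R$-module, $M$ is the cokernel of
\[
yI-Y\colon R^n\to R^n.
\]

Next, we show that the ideal of $R$ generated by the $j\times j$ minors of $yI-Y$ is principal for each $j$. Let $L$ be the fraction field of $\Lambda$, and let $d_j\in L[y]$ be the monic greatest common divisor of these minors. It divides the characteristic polynomial $d_n$, so $d_j\in\Lambda[y]$. Since $d_j$ is monic, it divides every $j\times j$ minor in $\Lambda[y]$. Let $\bar d_j\in\bbC[y]$ be defined in the same way from the reduction $\bar Y$ of $Y$ modulo $s$. The reduction of $d_j$ divides $\bar d_j$, and hence
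\begin{equation}\label{eq:degree}
\deg d_j\leq\deg\bar d_j.
\end{equation}

The invariant factors of $Y$ over $L$ are $g_j=d_j/d_{j-1}$, where $d_0=1$. They satisfy $g_1\mid\cdots\mid g_n$, and $L^n\cong\bigoplus_jL[y]/(g_j)$ as an $L[y]$-module. So the centralizer of $Y$ over $L$ has dimension
\[
\sum_{i,j}\deg g_{\min(i,j)}=n+2\sum_{j=1}^{n-1}\deg d_j.
\]
The same formula holds for $\bar Y$ and the polynomials $\bar d_j$. Since $\Coker(\ad Y)$ is free, the maps $\ad Y$ and $\ad\bar Y$ have the same rank, and the two centralizers have the same dimension. It follows that equality holds in (\ref{eq:degree}) for all $j$.

Consequently, the quotients of the $j\times j$ minors by $d_j$ have no common factor in $\bbC[y]$ after reduction modulo $s$. One of them is then non-zero at $s=y=0$, so it is a unit of $R$. This shows that the $j\times j$ minors generate the non-zero ideal $(d_j)\subset R$.

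Finally, let $Q$ be any square matrix over $R$ whose ideals of minors $I_j(Q)$ are all principal and non-zero. Since $R$ is local, $I_1(Q)$ is generated by one entry $f_1$ of $Q$. Row and column operations bring $Q$ to the block form $(f_1)\oplus Q'$, where $f_1$ divides all entries of $Q'$. Then $I_j(Q)=f_1I_{j-1}(Q')$. Since $R$ is a domain, the ideals of minors of $Q'$ are again principal and non-zero. By induction, $Q$ is equivalent to a diagonal matrix with entries $f_1\mid f_2\mid\cdots$. Applying this to $Q=yI-Y$ proves the proposition.
\end{proof}

\subsection{The support}

The divisibility in Proposition \ref{prop:local} forces the analytic branches of an irreducible curve to occur in the same summands. This is what allows us to detect singular points.

\begin{prop}\label{prop:support}
Let $F$ be a coherent sheaf on $S$ of dimension at most one. Let $x\in S$, and let $F'\subset F$ be a coherent subsheaf which is equal to $F$ outside $x$. Assume that $\Ext^1(F,F')=0$.
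\begin{enumerate}
\item For every $p\neq x$, the module $\widehat F_p$ has the form given in Proposition \ref{prop:local}.
\item Every integral curve $C\subset\Supp F$ is rational, and $C\setminus\{x\}$ is smooth.
\end{enumerate}
\end{prop}
\begin{proof}
Outside $x$ we have $\sExt^1(F,F')=\sExt^1(F,F)$. By Lemma \ref{lem:localglobal}, its stalk at $p\neq x$ has no non-zero submodule of finite length. This property is preserved by completion, so (1) follows from Proposition \ref{prop:local}.

Let $V$ be the quotient of $F\otimes\oO_C$ by its torsion subsheaf on $C$, and let $r>0$ be its rank. We claim that $V$ is locally free at every $p\in C\setminus\{x\}$. Put $R=\widehat\oO_{S,p}$, and write $\widehat F_p\cong\bigoplus_{i=1}^mR/(f_i)$ as in (1). The equation $g\in R$ of $C$ is a product of pairwise non-associated primes $g_1,\ldots,g_l$, one for each analytic branch. Since $C$ is irreducible, $\widehat V_p$ has rank $r$ along every branch. Hence
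\[
\#\{i\mid g_a\text{ divides }f_i\}=r\qquad\text{for }a=1,\ldots,l.
\]
As $f_1\mid\cdots\mid f_m$, each of these sets consists of the last $r$ indices. So $g$ divides $f_i$ for $i>m-r$, and $g$ is coprime to $f_i$ for $i\leq m-r$. Therefore $\widehat F_p/g\widehat F_p$ is the direct sum of $(R/(g))^r$ and a module of finite length. This gives $\widehat V_p\cong(R/(g))^r$ and proves the claim.

Let $\mu\colon C'\to C$ be the finite birational morphism which is the normalization over $x$ and an isomorphism elsewhere. If $x\notin C$, then $C'=C$. The quotient $V'$ of $\mu^*V$ by its torsion is locally free of rank $r$ on $C'$. Indeed, this holds over $x$ because $C'$ is smooth there, and it holds elsewhere by the claim.

A local homomorphism $F\to F'$, followed by the inclusion $F'\subset F$, induces a local endomorphism of $V'$. Taking its trace, we obtain a morphism of $\oO_S$-modules
\[
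\mathrm{tr}\colon\sHom(F,F')\to\mu_*\oO_{C'}.
\]
At the generic point $\eta$ of $C$, the module $F_\eta=F'_\eta$ is a non-zero direct sum of cyclic modules over the discrete valuation ring $\oO_{S,\eta}$. The projection onto one non-zero summand has trace one. Hence the cokernel of $\mathrm{tr}$ has finite length.

The functor $H^1(S,-)$ is right exact on sheaves of dimension at most one, and it vanishes on sheaves of finite length. So $\mathrm{tr}$ induces a surjection
\[
H^1(S,\sHom(F,F'))\twoheadrightarrow H^1(C',\oO_{C'}).
\]
The left side is zero by Lemma \ref{lem:localglobal}. Thus $C'$ is an integral projective curve of arithmetic genus zero, that is, $C'\cong\bbP^1$. This proves (2).
\end{proof}

\begin{thm}\label{thm:rigid}
Let $F$ be a coherent sheaf on $S$ of dimension at most one with $\Ext^1(F,F)=0$. Then all completed stalks of $F$ have the form given in Proposition \ref{prop:local}, and $\Supp F$ is a union of smooth rational curves.
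\end{thm}
\begin{proof}
Apply Proposition \ref{prop:support} with $F'=F$ and $x\notin\Supp F$. The form of the stalks shows that $\Supp F$ has no isolated points.
\end{proof}

\section{Truncations of skyscraper sheaves}

\subsection{Truncations on irregular surfaces}

In this subsection we assume that $q(S)>0$. We fix a t-structure $(\uU,\vV)$ which cuts $\oO_x$, and we write the truncation triangle as
\begin{equation}\label{eq:triangle}
A\xrightarrow{\ u\ }\oO_x\xrightarrow{\ v\ }B\longrightarrow A[1].
\end{equation}

\begin{lem}\label{lem:torsion}
All cohomology sheaves of $A$ and $B$ have dimension at most one.
\end{lem}
\begin{proof}
By (\ref{eq:orth}) and semicontinuity, there is an open neighborhood $W\subset\Pic^0(S)$ of $\oO_S$ such that
\[
\Hom(A\otimes L,B)=\Hom(A,B\otimes L)=0\qquad\text{for all }L\in W.
\]
Fix $L\in W$ and an isomorphism $\oO_x\otimes L\cong\oO_x$. By these vanishings, the isomorphism and its inverse lift to morphisms $A\otimes L\to A$ and $A\to A\otimes L$. Since $\Hom(A,B[-1])=0$, the identity of $\oO_x$ has only one lift to $A$, and similarly for $A\otimes L$. So the two morphisms are mutually inverse.

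If $\hH^i(A)$ has rank $r>0$, then taking determinants of $\hH^i(A)\otimes L\cong\hH^i(A)$ gives $L^{\otimes r}\cong\oO_S$ for all $L\in W$. This is impossible, since $\Pic^0(S)$ has positive dimension and only finitely many $r$-torsion points. The statement for $B$ follows from (\ref{eq:triangle}).
\end{proof}

\begin{lem}\label{lem:middle}
Put $F=\hH^0(A)$ and $F'=\hH^{-1}(B)$.
\begin{enumerate}
\item There is an exact sequence $0\to F'\to F\to\oO_x\to0$, and $\Ext^1(F,F')=0$.
\item For $i\neq0$, we have $\hH^i(A)\cong\hH^{i-1}(B)$ and $\Ext^1(\hH^i(A),\hH^i(A))=0$.
\item The support of $F$ contains a curve through $x$.
\end{enumerate}
\end{lem}
\begin{proof}
If $u=0$, then $B\cong\oO_x\oplus A[1]$. If $v=0$, then $A\cong\oO_x\oplus B[-1]$. Since $A$ and $B$ are non-zero, both cases contradict $\Hom(A,B[-1])=0$. So $u\neq0$ and $v\neq0$.

Let $t$ be the largest integer with $x\in\Supp\hH^t(A)$. Since $u\neq0$, Lemma \ref{lem:minimal}(2) gives $t\geq0$. Take $w\colon A\to\oO_x[-t]$ with $\hH^t(w)\neq0$. As $\Hom(A,B[-t])=0$, the morphism $w$ factors through $u[-t]$. Hence $\hH^0(u)\neq0$. So $\hH^0(u)$ is surjective and $\hH^0(v)=0$.

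The long exact sequence of (\ref{eq:triangle}) now gives the exact sequence in (1) and the isomorphisms in (2). By (\ref{eq:orth}) and Lemma \ref{lem:ss}, we have
\begin{equation}\label{eq:ext}
\Ext^1(\hH^i(A),\hH^j(B))=0\qquad\text{for all }j\leq i-1.
\end{equation}
The case $j=i-1$ completes the proof of (1) and (2).

Suppose that (3) fails. Then $x$ is an isolated point of $\Supp F$, so $F$ has a non-zero direct summand $M$ supported at $x$. By (\ref{eq:ext}), we have $\Ext^1(M,\hH^j(B))=0$ for all $j\leq-1$. Lemmas \ref{lem:point} and \ref{lem:torsion} show that $x\notin\Supp\hH^j(B)$ for all $j\leq-1$. Therefore
\[
\Hom(\oO_x,B)=\Hom(\oO_x,\hH^0(B)).
\]
This contradicts the facts that $v\neq0$ and $\hH^0(v)=0$.
\end{proof}

Proposition \ref{prop:support} applies to $F'\subset F$, but it allows a singularity at $x$. We exclude this by showing that the same t-structure cuts the other points of the curve.

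\begin{thm}\label{thm:cut}
Assume that $q(S)>0$, and that a t-structure on $\dD^b(S)$ cuts $\oO_x$. Then $x$ lies on a smooth rational curve. Moreover, the supports of both truncations of $\oO_x$ are unions of smooth rational curves.
\end{thm}
\begin{proof}
We keep the notation above. Let $C\subset\Supp F$ be an integral curve. By Lemma \ref{lem:middle}(1) and Proposition \ref{prop:support}, it is rational. So it is contained in a fiber $\Gamma$ of the Albanese morphism. Since $q(S)>0$, this fiber has dimension one. Choose a smooth point $x'\neq x$ of $C$ which lies on no other irreducible component of $\Gamma$.

The point $x'$ lies in the supports of both $\hH^0(A)$ and $\hH^{-1}(B)$. By Lemma \ref{lem:minimal}(1), we have $\Hom(A,\oO_{x'})\neq0$, so $\oO_{x'}\notin\vV$. By Lemma \ref{lem:point}, we have $\Ext^1(\oO_{x'},\hH^{-1}(B))\neq0$. Then $\Hom(\oO_{x'},B)\neq0$ by Lemma \ref{lem:ss}, so $\oO_{x'}\notin\uU$. Thus the t-structure cuts $\oO_{x'}$.

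Now apply Lemma \ref{lem:middle} and Proposition \ref{prop:support} to the truncation triangle of $\oO_{x'}$. We obtain an integral rational curve $C_1$ through $x'$ which is smooth outside $x'$. Being rational, $C_1$ is contained in $\Gamma$. By the choice of $x'$, we have $C_1=C$. So $C$ is smooth outside $x'$, and it is also smooth at $x'$.

We have shown that every curve in $\Supp F$ is a smooth rational curve. One of them passes through $x$ by Lemma \ref{lem:middle}(3), which proves the first assertion.

By Proposition \ref{prop:support}(1), no other point is isolated in $\Supp F$ either. Hence $\Supp F'=\Supp F$ is a union of smooth rational curves. The remaining cohomology sheaves of $A$ and $B$ are covered by Lemma \ref{lem:middle}(2) and Theorem \ref{thm:rigid}.
\end{proof}

\subsection{Constructing t-structures which cut a skyscraper sheaf}

\begin{lem}\label{lem:generated}
Let $G$ be a coherent sheaf on $S$ with $\End(G)=\bbC$ and $\Ext^1(G,G)=0$. Let $\uU$ be the extension closure of the objects $G[j]$ with $j\geq0$, and put
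\[
\vV=\{E\in\dD^b(S)\mid\Hom(G[j],E)=0\text{ for all }j\geq0\}.
\]
Then $(\uU,\vV)$ is a t-structure.
\end{lem}
\begin{proof}
We only need to construct the truncation triangle of an object $E\notin\vV$. Let $j\geq0$ be the largest integer with $\Hom(G[j],E)\neq0$, and let $E'$ be the cone of the evaluation map
\[
\Hom(G[j],E)\otimes G[j]\to E.
\]
This map induces an isomorphism on $\Hom(G[j],-)$. Since $\Ext^1(G,G)=0$, the long exact sequence gives $\Hom(G[i],E')=0$ for all $i\geq j$. After at most $j+1$ such steps we reach an object $B\in\vV$. By the octahedral axiom, the fiber of $E\to B$ lies in $\uU$.
\end{proof}

\begin{rmk}\label{rmk:ruled}
Assume that $q(S)>0$, and let $C\subset S$ be a smooth rational curve. It is contracted by the Albanese morphism, so $C^2\leq0$ by the Hodge index theorem. If $C^2=0$, then $S$ is an iterated blow-up of a $\bbP^1$-bundle over a smooth curve $T$ \cite[Proposition V.4.3]{BHPV}. In this case we call $S$ ruled, and we write $f\colon S\to T$ for the projection.
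\end{rmk}

Together with Theorem \ref{thm:cut}, the next proposition proves Theorem \ref{thm:B}.

\begin{prop}\label{prop:converse}
If $q(S)=0$, or if $x$ lies on a smooth rational curve $C$, then some t-structure cuts $\oO_x$.
\end{prop}
\begin{proof}
If $q(S)=0$, we apply Lemma \ref{lem:generated} to $G=\oO_S$. The ideal sheaf $I_x$ satisfies $H^0(S,I_x)=H^1(S,I_x)=0$, so $I_x[1]\in\vV$. Hence $\oO_S\to\oO_x\to I_x[1]$ is the truncation triangle.

Suppose that $q(S)>0$ and $C^2<0$. For $d\in\{0,-1\}$, the groups $H^1(C,\oO_C(d))$ and $H^0(C,\oO_C(d+C^2))$ vanish, so $\Ext^1(\oO_C,\oO_C(d))=0$. Thus Lemma \ref{lem:generated} applies to $G=\oO_C$, and the truncation triangle is $\oO_C\to\oO_x\to\oO_C(-1)[1]$.

In the remaining case $S$ is ruled. Since $Rf_*\oO_S=\oO_T$, the pair consisting of $f^*\dD^b(T)$ and the kernel of $Rf_*$ is a t-structure. Neither category contains $\oO_x$.
\end{proof}

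\section{The stability manifold of an irregular surface}

\subsection{Constructing non-geometric stability conditions}

We use a simple case of the gluing construction of Collins and Polishchuk \cite{CP10}.

\begin{lem}\label{lem:glue}
Let $\dD^b(S)=\langle\dD_1,\ldots,\dD_m\rangle$ be a semiorthogonal decomposition. Assume that each $\dD_i$ has a numerical stability condition $(Z_i,\aA_i)$ with the support property. Assume also that the cohomology sheaves of the objects of the hearts $\aA_i$ lie in a fixed finite range of degrees. Then there is $\sigma\in\Stab(S)$ such that every $\sigma$-stable object lies in one of the $\dD_i$.
\end{lem}
\begin{proof}
For $i>j$ there are no non-zero morphisms from $\dD_i$ to $\dD_j$. For $i<j$, the last assumption gives $\Hom(\aA_i,\aA_j[l])=0$ for all $l\ll0$. Shift the $i$-th stability condition by $[n_i]$, where $n_1\gg n_2\gg\cdots\gg n_m$. Then we have
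\[
\Hom(\aA_i,\aA_j[l])=0\qquad\text{for all }i\neq j\text{ and }l\leq1.
\]
By \cite[Lemma 2.1]{CP10}, the vanishing for $l\leq0$ implies that the extension closure $\aA$ of the $\aA_i$ is the heart of a bounded t-structure. By the vanishing for $l=0,1$, the abelian category $\aA$ is the direct sum of the $\aA_i$.

We have $K_{\mathrm{num}}(S)=\bigoplus_iK_{\mathrm{num}}(\dD_i)$, and $Z=\sum_iZ_i$ is a stability function on $\aA$. Its semistable objects of phase $\phi$ are the direct sums of $Z_i$-semistable objects of phase $\phi$. So the Harder--Narasimhan property and the support property follow from those of the summands. A stable object is indecomposable, and hence lies in one $\dD_i$.
\end{proof}

\begin{prop}\label{prop:nongeo}
Assume that $q(S)>0$ and that $x$ lies on a smooth rational curve $C$. Then there is $\sigma\in\Stab(S)$ for which $\oO_x$ is not stable.
\end{prop}
\begin{proof}
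By Remark \ref{rmk:ruled}, we have $C^2\leq0$. The case $C^2\leq-2$ is Theorem \ref{thm:TX}.

If $C^2=-1$, let $\pi\colon S\to S'$ be the blow-down of $C$. By \cite{Orl92}, we have
\[
\dD^b(S)=\langle\oO_C(-1),\pi^*\dD^b(S')\rangle.
\]
On $S'$ we take a stability condition from \cite{AB13}, whose heart consists of complexes with cohomology in degrees $-1$ and $0$. Then Lemma \ref{lem:glue} applies. The sheaf $\oO_x$ does not lie in the first component. It does not lie in the second one either, since $\Ext^1(\oO_x,\oO_C(-1))\neq0$.

If $C^2=0$, then $S$ is ruled. By \cite{Orl92}, there is a semiorthogonal decomposition of $\dD^b(S)$ in which two components have the form $f^*\dD^b(T)\otimes L$, with $L$ a line bundle, and each of the others is generated by one exceptional object. We apply Lemma \ref{lem:glue}, using slope stability on $T$. The support of an object in a component of the first kind is a union of fibers. The indecomposable objects in a component of the second kind are exceptional. So no component contains $\oO_x$.
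\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Assume that $q(S)>0$.
\begin{enumerate}
\item The sheaf $\oO_x$ is stable for every $\sigma\in\Stab(S)$ if and only if $x$ lies on no smooth rational curve.
\item We have $\Stab(S)=\Stab^{\mathrm{geo}}(S)$ if and only if $S$ contains no smooth rational curve. In this case $\Stab(S)$ is connected and contractible.
\end{enumerate}
\end{thm}
\begin{proof}
If $\oO_x$ is not stable for some $\sigma$, then a t-structure cuts it by Lemma \ref{lem:stable}. So $x$ lies on a smooth rational curve by Theorem \ref{thm:cut}. The converse is Proposition \ref{prop:nongeo}. This proves (1), and (2) follows from (1) and Theorem \ref{thm:geo}.
\end{proof}

\begin{cor}
The space $\Stab(S)$ is contractible and consists of geometric stability conditions in each of the following cases.
\begin{enumerate}
\item There is a surjective morphism from $S$ to a smooth curve of positive genus, and no irreducible component of a fiber, with its reduced structure, is isomorphic to $\bbP^1$.
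\item The Albanese morphism of $S$ is generically finite, and every integral curve contracted by it has positive arithmetic genus.
\item The surface $S$ is irregular, and its universal cover is a bounded domain in $\bbC^2$.
\end{enumerate}
\end{cor}
\begin{proof}
In each case $q(S)>0$. A morphism from $\bbP^1$ to a curve of positive genus or to an abelian variety is constant. So $S$ contains no smooth rational curve in cases (1) and (2). In case (3), a morphism $\bbP^1\to S$ lifts to the universal cover, and is therefore constant.
\end{proof}

Case (3) contains all irregular ball quotients, and all irregular free quotients of products of two curves of genus at least two. This includes those with $q(S)=1$, whose Albanese morphism has no finite fibers.

\end{document}
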